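\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand\R{{\mathbb{R}}}
\newcommand\C{{\mathbb{C}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\eps{{\varepsilon}}
\newcommand\ii{{\mathrm{i}}}
\newcommand\tr{\operatorname{trace}}
\newcommand\Var{\operatorname{Var}}
\newcommand\diag{\operatorname{diag}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\av[1]{\langle #1\rangle}
\newcommand\sP{{\mathsf P}}
\newcommand\sM{{\mathsf M}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Bulk universality whenever the semicircle law holds]{Bulk universality for all Wigner matrices that obey the semicircle law}
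\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be an $n\times n$ real symmetric or complex Hermitian Wigner matrix whose off-diagonal entries are built from rescaled copies of a fixed random variable $x$. Bulk universality is known when $x$ has a finite moment of order $2+\eps$. We prove that universality at every fixed bulk energy, with the semicircle density, holds if and only if $x$ obeys the central limit theorem with the same normalization. In particular, finite variance suffices. Under the same condition each single bulk gap is universal. These results follow from a general theorem on matrices with independent entries: if there are enough small random entries, then the local statistics are those of the Gaussian ensembles at every energy where the states are extended. For entries attracted to a stable law of any index, this gives universality throughout the delocalized phase.
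\end{abstract}

\maketitle

\section{Introduction}

Our subject is the local behaviour of the eigenvalues in the bulk of a large Wigner matrix. We use a definition in which no moment is required to be finite.

\begin{definition}[Wigner matrices]\label{def:wigner}
Fix real random variables $x$ and $\tilde x$, with $x$ non-constant, and positive numbers $b_n\to\infty$. Let $x_{\ell k},y_{\ell k}$ ($\ell<k$) be copies of $x$ and let $x_{\ell\ell}$ be copies of $\tilde x$, all independent. A \emph{Wigner matrix} of symmetry class $\beta\in\{1,2\}$ is the $n\times n$ Hermitian matrix $H$ with $h_{\ell\ell}=x_{\ell\ell}/b_n$ and, for $\ell<k$,
$$ h_{\ell k}=\frac{x_{\ell k}}{b_n}\quad(\beta=1),\qquad\qquad h_{\ell k}=\frac{x_{\ell k}+\ii y_{\ell k}}{\sqrt2\,b_n}\quad(\beta=2).$$
\end{definition}

The \emph{Gaussian ensemble} (GOE for $\beta=1$, GUE for $\beta=2$) is the case $b_n=\sqrt n$, $x\sim N(0,1)$, $\tilde x\sim N(0,2/\beta)$. Write $\lambda_1\le\dots\le\lambda_n$ for the eigenvalues of $H$, and $\rho_{sc}(u)=\frac1{2\pi}(4-u^2)_+^{1/2}$. Given a density $\rho$, we say that the \emph{correlations are universal at $u$} if, for every $k\ge1$ and $f\in C_c(\R^k)$,
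\begin{equation}\label{corr}
\E\sum_{i_1,\dots,i_k\text{ distinct}} f\big(n\rho(u)(\lambda_{i_1}-u),\dots,n\rho(u)(\lambda_{i_k}-u)\big)\to\int_{\R^k} f\,R^{(k)}_\beta .
\end{equation}
Here $R_\beta^{(k)}$ is the limiting bulk correlation function of the Gaussian ensemble \cite{Meh}. Thus $R_2^{(k)}(\alpha_1,\dots,\alpha_k)=\det(K(\alpha_i,\alpha_j))$, where $K(x,y)=\frac{\sin\pi(x-y)}{\pi(x-y)}$. Up to a factor $1+o(1)$, the left side of \eqref{corr} is the integral of $f$ against the rescaled $k$-point correlation function of $H$. There is no average over $u$.

We have two results on Wigner matrices.

\begin{theorem}[Universality at a fixed energy]\label{main1}
For a Wigner matrix the following are equivalent.
\begin{enumerate}
\item[(i)] For i.i.d. copies $x_\ell$ of $x$ and suitable constants $a_n$, the variables $(x_1+\dots+x_n-a_n)/b_n$ converge in law to $N(0,1)$.
\item[(ii)] The expected empirical spectral distribution converges weakly to $\rho_{sc}$.
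\item[(iii)] The correlations are universal at every $u\in(-2,2)$, with $\rho=\rho_{sc}$.
\end{enumerate}
In particular, \emph{(iii)} holds whenever $\Var x=1$ and $b_n=\sqrt n$.
\end{theorem}

For a limiting spectral distribution with density $\rho$, let $u_j$ denote its $j/n$-quantile. We say that the \emph{gaps are universal} for a range of indices $j$ if, for every $k\ge 1$ and $f\in C_c(\R^k)$, the quantity
\begin{equation}\label{gap}
\E f\big(n\rho(u_j)(\lambda_{j+1}-\lambda_j),\dots,n\rho(u_j)(\lambda_{j+k}-\lambda_j)\big)
\end{equation}
differs by $o(1)$, uniformly in that range, from the corresponding quantity for the Gaussian ensemble and $\rho_{sc}$.

\begin{theorem}[Universality of a single gap]\label{main2}
Let $H$ be a Wigner matrix satisfying \emph{(i)}, and fix $\eps>0$. Then the gaps are universal for $\eps n\le j\le(1-\eps)n$, with $\rho=\rho_{sc}$.
\end{theorem}

For $\beta=2$ the limiting law of one GUE gap is known \cite{Tao}. Hence $\P(n\rho_{sc}(u_j)(\lambda_{j+1}-\lambda_j)\le s)$ tends to $\int_0^s\frac{d^2}{d\alpha^2}\det(1-\mathcal K_\alpha)\,d\alpha$, where $\mathcal K_\alpha$ is the operator with kernel $K$ on $L^2((0,\alpha))$.

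Both theorems come from a statement about a wider class of matrices. Let $a$ range over the real off-diagonal coordinates of a Hermitian matrix. Each pair $i<j$ carries a coordinate with direction $\Delta_a=e_ie_j^*+e_je_i^*$ and, if $\beta=2$, a second one with $\Delta_a=\ii(e_ie_j^*-e_je_i^*)$.

\begin{definition}[Admissible matrices and extended energies]\label{def:adm}
Let $H=A_0+\sum_a x_a\Delta_a+\diag(\tilde x_\ell)$. Here $A_0$ is any deterministic Hermitian matrix (real if $\beta=1$), and the $x_a,\tilde x_\ell$ are independent real random variables whose laws may depend on $n$. We call $H$ \emph{admissible with exponent} $\gamma\in(0,2)$ if, for some $c_0\in(0,\frac1{10}]$, all large $n$ and all $a$:
\begin{enumerate}
\item[(A1)] $\P(|x_a|>n^{-c_0})\le n^{-c_0}$;
\item[(A2)] $\Var\big(x_a\,\big|\,|x_a|\le r\big)\ge c_0r^\gamma/n$ for $n^{-c_0}\le r\le1$;
\item[(A3)] the expected empirical spectral distribution converges weakly to a probability measure $\mu$.
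\end{enumerate}
For $z=u+\ii\eta$ with $\eta>0$, put
$$G(z)=(H-z)^{-1},\qquad m(z)=\frac1n\tr G(z),\qquad \Theta(z)=\frac1n\sum_\ell\min(\Im G_{\ell\ell}(z),1),$$
and let $m_\mu(z)=\int(y-z)^{-1}d\mu(y)$. An energy $u$ is \emph{extended} if
$$\liminf_{\eta\to0}\ \liminf_{n\to\infty}\ \E\,\Theta(u+\ii\eta)>0 .$$
\end{definition}

The limit in $n$ is taken first, so this is a condition on the global scale only. An event holds \emph{with overwhelming probability} (w.o.p.) if, for each fixed $D$ and all large $n$, it fails with probability at most $n^{-D}$, uniformly in any parameters.

\begin{theorem}[Universality at extended energies]\label{main3}
Let $H$ be admissible with exponent $\gamma$.
\begin{enumerate}
\item[(a)] The extended energies form an open set, on which $\mu$ has a continuous positive density $\rho$. If $\gamma<1$, then every $u$ with $\liminf_{\eta\to0}\Im m_\mu(u+\ii\eta)>0$ is extended.
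\end{enumerate}
Fix a compact interval $I$ of extended energies, and $\delta>0$.
\begin{enumerate}
\item[(b)] W.o.p., $m(z)=m_\mu(z)+o(1)$ uniformly for $u\in I$ and $n^{-1+\delta}\le\eta\le10$, and every unit eigenvector with eigenvalue in $I$ has all coordinates of modulus at most $n^{-1/2+\delta}$.
\item[(c)] The correlations are universal at every $u\in I$, and the gaps are universal for the indices with $u_j\in I$.
\end{enumerate}
\end{theorem}

Now take $\beta=1$ in Definition \ref{def:wigner}, let $x$ be in the domain of attraction of a stable law of index $\alpha\in(0,2)$, and let $n\P(|x|>b_n)\to1$. Then $H$ is called a \emph{L\'evy matrix}. It satisfies (A3) with a measure $\mu_\alpha$ depending only on $\alpha$ \cite{BAG}.

\begin{corollary}[L\'evy matrices]\label{levy}
For every $\alpha\in(0,2)$, a L\'evy matrix satisfies conclusions \emph{(b)} and \emph{(c)} on every compact interval of extended energies. If $\alpha>1$, then every $u$ with $\liminf_{\eta\to0}\Im m_{\mu_\alpha}(u+\ii\eta)>0$ is extended.
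\end{corollary}

Let us place these results among the earlier ones. After the Gaussian case \cite{Meh}, Johansson \cite{Joh} treated complex matrices with a Gaussian component. Regularity or moment matching conditions replaced that hypothesis in \cite{EPRSY} and \cite{TV1}. Erd\H os, Ram\'irez, Schlein, Tao, Vu and Yau \cite{ERSTVY} then proved energy-averaged forms of \eqref{corr} and of the gap law for $\beta=2$, assuming only subexponential decay. The averaging was removed in \cite{TV2,EY,BEYY,LSY}, and the decay was relaxed to $4+\eps$ moments in \cite{EKYY}. The weakest moment condition known to us is that of Aggarwal \cite{Agg}, who proved fixed energy and gap universality with $2+\eps$ moments and remarked that finite variance should plausibly suffice. Johansson \cite{Joh2} had handled finite variance for $\beta=2$ in the presence of a Gaussian component of order one. Theorem \ref{main1} confirms Aggarwal's prediction and finds the exact condition. The equivalence of (i) and (ii) is close to results of Chin \cite{Chin}; the main assertion is that they imply (iii).

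For L\'evy matrices, GOE statistics are predicted throughout the delocalized phase \cite{TBT}. Aggarwal, Lopatto and Yau \cite{ALY} proved this at nonzero energies for $1<\alpha<2$, and at sufficiently small energies for all but countably many $\alpha$. Their entries are symmetric, and are finite variance perturbations of an exactly stable variable. Corollary \ref{levy} needs neither restriction, and it covers the whole delocalized phase in the following sense. For fixed $z$, the entry $G_{\ell\ell}(z)$ converges in law to a diagonal resolvent entry $R_\star(z)$ of a limiting tree \cite{BCC}. So $u$ is extended exactly when $\Im R_\star(u+\ii\eta)$ does not tend to zero in probability along any sequence $\eta\to0$. This is the notion of delocalization studied by Aggarwal, Bordenave and Lopatto \cite{ABL}, who give an explicit sufficient condition for it when $\alpha<1$.

The idea of the proof is as follows. By (A2), the entries of size at most $r$ contain a matrix $W$ of variance $t\asymp r^\gamma$ per row. We show that, up to an error of about $r^2$, adding $W$ acts on $m$ like free convolution with a semicircle law. Since $r^2\ll t$, this forces the resolvent to be nearly constant between the heights $2\eta$ and $\eta$, if $r$ is a small power of $\eta$. The errors are summable over dyadic $\eta$, so information at one fixed height passes down to microscopic scales. No stability analysis of an equation for $m_\mu$ is needed. The local statistics then follow from the results of \cite{LSY,LY} on Dyson Brownian motion and a comparison argument.

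Several ingredients are borrowed. Conditioning on the positions of the large entries comes from \cite{Agg,ALY}, and \cite{ALY} treats the small entries as Gaussian noise at a single scale. The Laplace transform argument in Lemma \ref{bound} is in the spirit of \cite{BG}, and Lemma \ref{split} uses stochastic localization \cite{Eld}. The moment bounds on a self-consistent equation follow the approach of \cite{HKR}, Lemma \ref{stab} is a perturbed form of subordination \cite{Bia}, and the induction in steps of $n^{-\eps}$ is as in \cite{KY}. The comparison uses a flow as in \cite{BY} and regularized eigenvalues as in \cite{LLM}.

The method has limits. For $\alpha\le1$ it does not locate the extended energies, and it says nothing about the Poisson statistics expected at localized energies. See Section \ref{remarks}.

\section{Proof of theorems}

\subsection{Preliminaries}

Until Section \ref{sec:wigner}, $H$ is admissible and $n$ is large. Constants $c,C>0$ may depend on $\gamma$, $c_0$, moment exponents and quantities declared fixed, but not on $n$, indices or spectral parameters. The letter $N$ denotes an absolute constant that may grow from line to line. We write $\av B=\frac1n\tr B$ and $m_B(z)=\av{(B-z)^{-1}}$. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable, and $\partial_a$ for the derivative in the direction $\Delta_a$.

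For $i\ne j$, let $\Pi$ be the projection onto the span of $e_i,e_j$, and set
$$\Gamma_{ij}(z)=\sup_R\|\Pi(H+R-z)^{-1}\Pi\|,$$
where $R$ ranges over the Hermitian matrices with $R=\Pi R\Pi$. We call such an $R$ a \emph{block perturbation}. The Ward identity $GG^*=G^*G=\Im G/\eta$ gives $\|\Pi G^2\Pi\|\le\|\Pi G\Pi\|/\eta$, and therefore
\begin{equation}\label{mono}
\Gamma_{ij}(u+\ii\eta)\le(y/\eta)\,\Gamma_{ij}(u+\ii y)\qquad(0<\eta\le y).
\end{equation}
Let $|G|=(GG^*)^{1/2}$. Differentiating $|\lambda-u-\ii y|^{-1}$ in $y$ shows that, for $\eta\le1$,
\begin{equation}\label{absG}
|G(u+\ii\eta)|_{\ell\ell}\le1+\int_\eta^1\Im G_{\ell\ell}(u+\ii y)\,\frac{dy}y .
\end{equation}
Changing or deleting two rows and columns of $H$ changes $G$ by a matrix of bounded rank and of norm at most $2/\eta$. Hence
\begin{equation}\label{rank}
\text{the vector }(G_{\ell\ell})_\ell\text{ changes by }O(1/\eta)\text{ in the }\ell^1\text{ norm.}
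\end{equation}
By McDiarmid's inequality, applied to the rows of the upper triangle, it follows that for $\eta\ge n^{-c_0}$ and any $1$-Lipschitz $\psi$, w.o.p.
\begin{equation}\label{conc}
\Big|\frac1n\sum_\ell\big(\psi(G_{\ell\ell})-\E\psi(G_{\ell\ell})\big)\Big|\le n^{-1/4}.
\end{equation}
Finally, if $w$ is centered with values in $[-2r,2r]$, there is a random variable $w^*$ with values in the same interval (the zero bias transform \cite{GR}) such that
\begin{equation}\label{zero}
\E\,w\psi(w)=\E w^2\cdot\E\psi'(w^*)\qquad\text{for all }\psi\in C^1 .
\end{equation}

\subsection{Bounds on the resolvent entries}

\begin{lemma}\label{bound}
Fix $\delta,b>0$. Let $n^{-1+\delta}\le\eta\le1$ and $1\le L\le\log n$. Suppose that w.o.p.
$$\max_\ell|G_{\ell\ell}(z)|\le n^{c_0}\qquad\text{and}\qquad\frac1n\sum_\ell\min(\Im G_{\ell\ell}(z),L)\ge b .$$
Then $\|\Gamma_{ij}(z)\|_p\le CL^{\gamma/(2-\gamma)}$ for each $p$, where $C$ depends only on $p,b,\gamma,c_0$.
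\end{lemma}

\begin{proof}
Delete the rows and columns $i,j$. Let $B_0$ be the imaginary part of the resolvent of this minor, and let $y_i,y_j\in\C^{n-2}$ be what remains of columns $i$ and $j$. Let $q_i$ be the squared distance from $B_0^{1/2}y_i$ to the span of $B_0^{1/2}y_j$, and define $q_j$ symmetrically. Taking imaginary parts in the Schur complement formula gives
$$\Gamma_{ij}^{-1}\ge\min_{|v_1|^2+|v_2|^2=1}\|B_0^{1/2}(v_1y_i+v_2y_j)\|^2\ge\tfrac12\min(q_i,q_j).$$
We have $q_i=y_i^*By_i$ with $B=B_0^{1/2}(1-\Pi_0)B_0^{1/2}$, where $\Pi_0$ projects onto $B_0^{1/2}y_j$. The matrix $B$ is independent of $y_i$, and $0\le B\le 1/\eta$. By \eqref{rank} and $\tr(B_0-B)\le1/\eta$, we have $\sum_\ell|B_{\ell\ell}-\Im G_{\ell\ell}|\le C/\eta$. So w.o.p.
\begin{equation}\label{Bgood}
\frac1n\sum_{\ell:\,B_{\ell\ell}\le2n^{c_0}}\min(B_{\ell\ell},L)\ge\frac b2 .
\end{equation}
We condition on such a $B$.

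The characteristic function $\phi$ of any $x_a$ satisfies
\begin{equation}\label{char}
|\phi(s)|\le\exp\big(-cn^{-1}r^\gamma\min(s^2,r^{-2})\big)\qquad(|s|\le n^{c_0},\ n^{-c_0}\le r\le1).
\end{equation}
Indeed, let $x_a'$ be an independent copy of $x_a$. For $|s|\le1/r$, (A1) and (A2) give
$$1-|\phi(s)|^2\ge\tfrac14s^2\,\E\big[(x_a-x_a')^2;\ |x_a|,|x_a'|\le r\big]\ge cs^2r^\gamma/n .$$
For larger $|s|$, use this with $1/|s|$ in place of $r$, and recall that $\gamma<2$.

Let $g\in\C^{n-2}$ have independent standard Gaussian real and imaginary parts. Then $v_\ell=\Re(B^{1/2}g)_\ell$ has law $N(0,B_{\ell\ell})$. For $\xi>0$ we have $e^{-\xi q_i}=\E_g\exp(\ii\sqrt{2\xi}\,\Re(g^*B^{1/2}y_i))$. Integrating first over the real parts of $y_i$, with characteristic functions $\phi_\ell$, we get
$$\E(e^{-\xi q_i}\mid B)\le\E_g\prod_\ell|\phi_\ell(\sqrt{2\xi}\,v_\ell)| .$$
Put $\psi(v)=\min\big(|v|,\sqrt L,(2n^{c_0/2}-|v|)_+\big)$ and $\Sigma=(\frac1n\sum_\ell\psi(v_\ell)^2)^{1/2}$. By \eqref{Bgood}, $\E_g\Sigma^2\ge c$. Also $\Sigma$ is an $(n\eta)^{-1/2}$-Lipschitz function of $g$. By Gaussian concentration, $\Sigma\ge c$ outside an event of probability $e^{-cn\eta}$.

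If $2n^{-c_0/2}\le r\le1$ and $2\xi\le1/(Lr^2)$, then \eqref{char} bounds the product by $\exp(-c\xi r^\gamma\Sigma^2)$. Choose $\xi r^\gamma=\min(r^{\gamma-2}/(2L),n\eta)$. Markov's inequality yields
$$\P(q_i\le cr^\gamma\mid B)\le2\exp\big(-c\min(r^{\gamma-2}/L,\,n\eta)\big).$$
The same holds for $q_j$. At the smallest allowed $r$ the right side is below every power of $n$, and $\Gamma_{ij}\le n$ always. Integrating this tail bound proves the lemma.
\end{proof}

We can now prove the second sentence of Theorem \ref{main3}(a). Let $\gamma<1$, and fix $z$ with $\eta\le1$ and $\Im m_\mu(z)\ge4b$. For large $n$ we have $\E\Im m\ge3b$. Let $L\in[1,1/\eta]$ be the least number with $\frac1n\sum_\ell\E\min(\Im G_{\ell\ell},L)\ge2b$. Lemma \ref{bound} applies, by \eqref{conc}. If $L>1$, then equality holds in the definition of $L$, so
$$b\le\frac1n\sum_\ell\E(\Im G_{\ell\ell}-L)_+\le CL^{1-p+p\gamma/(2-\gamma)} .$$
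The exponent is negative for large $p$, because $\gamma<1$. Thus $L\le C$ with $C$ independent of $\eta$, and $\E\Theta(z)\ge2b/C$, as required.

\subsection{The effect of the small entries}

\begin{lemma}\label{split}
Let $n^{-c_0}\le r\le1$ and $t=c_0r^\gamma$. On an enlarged probability space there are a $\sigma$-algebra $\mathcal F$ and a decomposition $H=A+W$, $W=\sum_aw_a\Delta_a$, with the following properties. The matrix $A$ and the indicators $\chi_a=1_{|x_a|>r}$ are $\mathcal F$-measurable. Given $\mathcal F$, the $w_a$ are independent and centered, with
$$|w_a|\le2r,\qquad\E(w_a^2\mid\mathcal F)=\frac t{\beta n}(1-\chi_a).$$
The pairs $(x_a,w_a)$ are independent of each other and of the diagonal.
\end{lemma}

\begin{proof}
A law $\nu$ on $[-r,r]$ of variance at least $v>0$ is a mixture of laws on $[-r,r]$ of variance exactly $v$. To see this, let $X\sim\nu$ and $Y_s=sX+B_s$, where $B_s$ is an independent Brownian motion. The law $\nu_s$ of $X$ given $Y|_{[0,s]}$ is proportional to $e^{yY_s-sy^2/2}\nu(dy)$. Its variance is continuous in $s$ and has expectation at most $\E(X-Y_s/s)^2=1/s$. So the variance equals $v$ at some finite stopping time $T$. Optional stopping gives $\E\nu_T=\nu$.

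Apply this with $v=t/(\beta n)$ to the law of $x_a$ given $|x_a|\le r$, which (A2) allows. Independently for each $a$, sample $\chi_a$. If $\chi_a=1$, reveal $x_a$ and put $w_a=0$. Otherwise reveal the component $\nu_T$, sample $x_a$ from it, and let $w_a$ be $x_a$ minus the mean of $\nu_T$. Let $\mathcal F$ be generated by the $\chi_a$, the revealed data and the diagonal.
\end{proof}

For the rest of this subsection we fix $\delta>0$, and take $u\in\R$ and
\begin{equation}\label{range}
n^{-1+\delta}\le\eta\le1,\qquad\omega=\max\big(n^{-c_0},(n\eta)^{-1}\big),\qquad\omega^{1/10}\le r\le1 .
\end{equation}
We assume that, for some number $\Lambda_0\ge1$ and every $q$,
\begin{equation}\label{apriori}
\|\Gamma_{ij}(u+\ii y)\|_q\le C_q\Lambda_0\qquad(i\ne j,\ \eta\le y\le1),
\end{equation}
and we put $\Lambda=\Lambda_0\log(3/\eta)$. Let $z,z'\in u+\ii[\eta,1]$, possibly equal, and write $G=G(z)$, $G'=G(z')$, $m=m(z)$.

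Set $d_\ell=1+|G(u+\ii\eta)|_{\ell\ell}$. For a coordinate $a$ carried by $i,j$, set $\Gamma_a=1+\Gamma_{ij}(z)+\Gamma_{ij}(z')$. Let $\Xi$ be the maximum of all the $d_\ell$ and $\Gamma_a$. By \eqref{absG}, $\|d_\ell\|_q+\|\Gamma_a\|_q\le C\Lambda$ for every $q$, so $\|\Xi\|_q\le Cn^\eps\Lambda$ for every $\eps>0$. As $\omega$ is at most a fixed negative power of $n$, we obtain
\begin{equation}\label{Xi}
\|\Xi^N\omega^{1/2}\|_p\le C\Lambda^N\omega^{2/5}\le C\Lambda^Nr^4\le C\Lambda^Nr^2t .
\end{equation}

\begin{lemma}\label{ibp}
Let $B$ be an $\mathcal F$-measurable matrix with $\|B\|\le C/t$. Let $Y$ be either the identity or $\diag(\overline{G'_{\ell\ell}})$. Let $F$ be a function of $A$ and $W$ that is smooth in $W$. Let $F^*$ be a random variable such that $|F|\le F^*$ and $|\partial_aF|\le\omega^{1/2}F^*$, and such that these bounds persist when the single variable $w_a$ is moved within $[-2r,2r]$. Then for each $p>1$,
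$$\big|\E\,F\av{YB(W+tm)G}\big|\le C\Lambda^Nr^2\|F^*\|_p,\qquad\|\av{YBG}\|_p\le C\Lambda^N/t .$$
\end{lemma}

\begin{proof}
Put $T=GYB$. For a coordinate $a$ carried by $i,j$, a \emph{monomial} is one of the sums
$$T_{k_1k_0}=\sum_\ell B_{\ell k_0}G_{k_1\ell}Y_{\ell\ell},\qquad\sum_\ell B_{\ell k_0}G_{k_1\ell}\,\overline{G'_{\ell k_2}G'_{k_3\ell}},$$
with all $k$'s in $\{i,j\}$. It is \emph{pure} if its $k$'s are all equal, and \emph{mixed} otherwise. Let $\sP_a$ and $\sM_a$ be the sums of the moduli of the pure and of the mixed monomials. Let $o_a$ be the sum of the moduli of the off-diagonal entries of $\Pi G\Pi$ and $\Pi G'\Pi$.

\emph{Step 1: sums of monomials.} Write $G=|G|^{1/2}U|G|^{1/2}$ with $U$ unitary, and do the same for $G'$. This expresses each of $G_{i\ell}$, $\overline{G'_{\ell i}}$, $\overline{G'_{i\ell}}$ as the inner product of a vector depending only on $\ell$ and a vector depending only on $i$. Their squared norms are at most $d_\ell$ and $d_i$. By taking tensor products, a product $K_{\ell i}$ of $k$ such factors has the same form, with bounds $d_\ell^k$ and $d_i^k$. Since $\|B\otimes1\|=\|B\|$, for any $s_i\ge0$ and $y_\ell\in\C$ we have
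\begin{equation}\label{gram}
\sum_is_i\Big|\sum_\ell B_{\ell i}\,y_\ell K_{\ell i}\Big|\le\|B\|\Big(\sum_\ell|y_\ell|^2d_\ell^k\Big)^{1/2}\Big(\sum_is_i^2d_i^k\Big)^{1/2}.
\end{equation}
In particular $\sum_i|T_{ii}|\le\|B\|\sum_\ell d_\ell^3$, which proves the second claim.

Apply \eqref{gram} for each fixed $j$ to the monomials with $k_0=i$, and symmetrically to those with $k_0=j$. For a pure monomial, $|y_\ell|^2d_\ell^k\le d_\ell^3$. For a mixed one, $y_\ell$ contains a resolvent entry with indices $\ell$ and $j$, so $\sum_\ell|y_\ell|^2\le\Xi^N/\eta$ by the Ward identity. Hence, for any $s_a\ge0$,
\begin{equation}\label{sums}
\begin{split}
\frac t{n^2}\sum_as_a\sP_a&\le C\Big(\frac1n\sum_\ell d_\ell^3\Big)^{1/2}\Big(\frac1{n^2}\sum_as_a^2(d_i^3+d_j^3)\Big)^{1/2},\\
\frac t{n^2}\sum_a\sM_a&\le C\,\Xi^N\omega^{1/2}.
\end{split}
\end{equation}

\emph{Step 2: one coordinate.} Let $S_a=\tr(\Delta_aT)$. Using $\partial_aG=-G\Delta_aG$, and the same rule for $G'$, we find
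\begin{gather*}
S_a=O(\sM_a),\qquad\partial_aS_a=-(G_{jj}T_{ii}+G_{ii}T_{jj})+O(\Gamma_a\sM_a),\\
\partial_a^2S_a=O\big(\Gamma_a^2(\sM_a+o_a\sP_a)\big).
\end{gather*}
The last bound is a parity count. Each term of $\partial_a^2S_a$ is one monomial times at most two entries of $\Pi G\Pi$ or $\overline{\Pi G'\Pi}$. Its three factors $\Delta_a$ supply the index $i$ exactly three times. If the monomial were pure and the entries all diagonal, this number would be even.

Now move $w_a$ by $h$, where $|h|\le4r$, and let $G^h$ be the new resolvent. Then $G^h=G-GQG$, where $Q=h\Delta_a-h^2\Delta_aG^h\Delta_a$ satisfies $Q=\Pi Q\Pi$ and $\|Q\|\le Cr\Gamma_a$. The same holds for $G'$. So each monomial changes by $O(r\Gamma_a^N(\sP_a+\sM_a))$, and $o_a$ changes by $O(r\Gamma_a^N)$. Also $F$ changes by $O(\omega^{1/2}F^*)$. Integrating the bound on $\partial_a^2S_a$, we conclude that everywhere in the range of $w_a$,
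$$\partial_a(FS_a)=-F(G_{jj}T_{ii}+G_{ii}T_{jj})+O\Big(F^*\Gamma_a^N\big(\sM_a+(r^2+o_a+\omega^{1/2})\sP_a\big)\Big),$$
where the right side is evaluated at the original $w_a$. Apply \eqref{zero}, conditionally on $\mathcal F$ and the other variables. This gives
$$\E\,w_aFS_a=-\frac t{\beta n}\E F(G_{jj}T_{ii}+G_{ii}T_{jj})+O\Big(\frac tn\E F^*\Gamma_a^N\big(\sM_a+(r^2+o_a+\omega^{1/2}+\chi_a)\sP_a\big)\Big).$$

\emph{Step 3: summation.} We have $\av{YBWG}=\frac1n\sum_aw_aS_a$. The main terms add up to the expectation of $F$ times
$$-\frac t{n^2}\sum_{i\ne j}G_{jj}T_{ii}=-tm\av{YBG}+O(\Xi^N/n).$$
This cancels the term $tm$ in the statement. We bound the errors by \eqref{sums}. The terms containing $r^2$ contribute $\E F^*\mathcal E$ with $\|\mathcal E\|_q\le C\Lambda^Nr^2$ for every $q$, by H\"older's inequality. For the remaining terms we bound $\Gamma_a$ and $d_\ell$ by $\Xi$. The Ward identity gives $n^{-2}\sum_ao_a^2\le C\Xi\omega$, and (A1) with Chernoff's inequality gives $\|n^{-2}\sum_a\chi_a\|_q\le C\omega$. So \eqref{Xi} gives the same bound for these terms. One more application of H\"older's inequality finishes the proof.
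\end{proof}

\begin{proposition}\label{sub}
Assume \eqref{range} and \eqref{apriori}, and fix a compact subset $\Omega$ of the open upper half plane. For every integer $p\ge2$,
\begin{equation}\label{sub1}
\big\|1_{m\in\Omega}\,\big(m-m_A(z+tm)\big)\big\|_p\le C\Lambda^Nr^2 .
\end{equation}
Moreover, for every deterministic $\zeta\in\Omega$, the quantity $\mathcal V=\frac1n\sum_\ell|G_{\ell\ell}-G'_{\ell\ell}|^2$ satisfies
\begin{equation}\label{sub2}
\|\mathcal V\|_p\le C\Lambda^N\Big(r^2+\frac{|z-z'|}t+\|m(z)-\zeta\|_{2p}+\|m(z')-\zeta\|_{2p}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $M_\zeta=(A-z-t\zeta)^{-1}$, so that $\|M_\zeta\|\le1/(t\Im\zeta)$. For $z''\in\{z,z'\}$, the resolvent identity gives
\begin{equation}\label{res}
G(z'')-M_\zeta=-M_\zeta\big(W+tm(z'')\big)G(z'')+\big(z''-z+t(m(z'')-\zeta)\big)M_\zeta G(z'').
\end{equation}
Choose a smooth cutoff $\varphi$ that equals $1$ on $\Omega$, and a circle in the upper half plane that encloses its support. The function $Z(\zeta)=\varphi(\zeta)(\zeta-\av{M_\zeta})$ and its gradient are $O(1/t)$. By \eqref{res} with $z''=z$ and $\zeta=m$, and Cauchy's formula on the circle,
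$$|Z(m)|^{2p}=-\frac1{2\pi\ii}\oint F_\zeta\,\av{M_\zeta(W+tm)G}\,d\zeta,\qquad F_\zeta=\frac{\varphi(m)\overline{Z(m)}\,|Z(m)|^{2p-2}}{\zeta-m}.$$
Everywhere in the range of $w_a$ we have $|\partial_am|\le\frac2n\|\Pi G^2\Pi\|\le2\Xi\omega$. So Lemma \ref{ibp} applies to $F_\zeta$ with $F^*=C(|Z(m)|+\Xi\omega^{1/2}/t)^{2p-1}$. Together with \eqref{Xi}, it gives
$$\|Z(m)\|_{2p}^{2p}\le C\Lambda^Nr^2\big(\|Z(m)\|_{2p}+\Lambda^Nr^2\big)^{2p-1}.$$
This implies \eqref{sub1}.

Next, $\mathcal V$ is a sum of four terms $\pm\av{Y(G(z'')-M_\zeta)}$, where $Y$ is $\diag(\overline{G_{\ell\ell}})$ or $\diag(\overline{G'_{\ell\ell}})$. Everywhere in the range of $w_a$ we have $|G_{\ell\ell}|\le C\Xi^3$ and $\sum_\ell|\partial_aG_{\ell\ell}|\le2\Xi/\eta$, and likewise for $G'$. Hence $|\partial_a\mathcal V|\le C\Xi^4\omega$. So $F=\mathcal V^{p-1}$ is allowed in Lemma \ref{ibp}, with $F^*=C(\mathcal V+\Xi^4\omega^{1/2})^{p-1}$. Insert \eqref{res} into $\E F\mathcal V$, and apply the two bounds of that lemma to its two terms. If $\mathcal R$ denotes the right side of \eqref{sub2}, we get $\|\mathcal V\|_p^p\le C\mathcal R(\|\mathcal V\|_p+\mathcal R)^{p-1}$. This proves \eqref{sub2}.
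\end{proof}

The equation in \eqref{sub1} is stable, whatever the matrix $A$ is.

\begin{lemma}\label{stab}
Let $0<b,t\le1$ and $0\le e\le b^3t/4$. Suppose that $\Im z_k>0$, $\Im m_k\ge b$ and $|m_k-m_A(z_k+tm_k)|\le e$ for $k=1,2$. Then
$$|m_1-m_2|\le\frac8{b^2}\Big(\frac{|z_1-z_2|}{t^2}+\frac et\Big).$$
\end{lemma}

\begin{proof}
Let $M_k=(A-z_k-tm_k)^{-1}$ and $J=t\av{M_1M_2}$. We have
$$t\av{|M_k|^2}=\frac{t\Im\av{M_k}}{\Im(z_k+tm_k)}\le1+\frac eb ,$$
so $|J|\le2$. Also $\av{|M_1-M_2^*|^2}\ge(\Im\av{M_1}+\Im\av{M_2})^2\ge b^2$. Therefore
$$\Re(1-J)=1-\tfrac t2\av{|M_1|^2+|M_2|^2}+\tfrac t2\av{|M_1-M_2^*|^2}\ge\frac{tb^2}2-\frac eb\ge\frac{tb^2}4 .$$
By the resolvent identity, $(1-J)(m_1-m_2)$ is within $2e$ of $(z_1-z_2)J/t$. The claim follows.
\end{proof}

\subsection{The local law}

\begin{proposition}\label{local}
Every extended energy $u_0$ is the center of a closed interval $I_0$ of extended energies, to which $m_\mu$ extends continuously with positive imaginary part. Fix $\delta>0$ and $p$. Uniformly for $u\in I_0$ and $n^{-1+\delta}\le\eta\le10$, we have $\|\Gamma_{ij}(z)\|_p\le C$, and w.o.p. $m(z)=m_\mu(z)+o(1)$.
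\end{proposition}

\begin{proof}
Put $\kappa=(2-\gamma)/100$.

\emph{Step 1: heights above $n^{-c_0}$.} Apply Harnack's inequality to the positive harmonic functions $\Im G_{\ell\ell}$, around the points $u_0+\ii2^{-k}$. Since $u_0$ is extended, we find $b\in(0,1)$ with the following property. For every fixed $\eta_0\le1/2$ and all large $n$,
$$\E\Theta(u+\ii y)\ge4b\qquad(|u-u_0|\le\eta_0,\ \eta_0\le y\le1).$$
We take $\eta_0$ small in terms of $b$; the constants in this step do not depend on $\eta_0$. Let $I_0=[u_0-\eta_0,u_0+\eta_0]$. We claim that, for $u\in I_0$ and $n^{-c_0}\le\eta\le\eta_0$, we have $\E\Theta(u+\ii\eta)\ge2b$ and
\begin{equation}\label{step}
\frac1n\sum_\ell\E|G_{\ell\ell}(u+\ii\eta)-G_{\ell\ell}(u+\ii y)|\le C\eta^\kappa\qquad(\eta\le y\le2\eta).
\end{equation}

We argue by downward induction on the dyadic range of $\eta$. Assume the claim at heights at least $2\eta$. Since $\Im G_{\ell\ell}(u+\ii y)/y$ decreases in $y$, we have $\E\Theta(u+\ii y)\ge b$ for $\eta\le y\le1$. By \eqref{conc} and Lemma \ref{bound} with $L=1$, the bound \eqref{apriori} holds with $\Lambda_0=1$. Thus at these heights $\E m$, and w.o.p. $m$, lie in a compact set $\Omega$ of the upper half plane that depends only on $b,\gamma,c_0$.

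Let $z=u+\ii\eta$, $z'=u+\ii y$ with $y\le2\eta$, and take $r=\eta^{1/10}$, which satisfies \eqref{range}. With $e=r^2\eta^{-\kappa}$ we have $e/t\le C\eta^{9\kappa}$ and $|z-z'|/t^2\le C\eta^{3/5}$. By \eqref{sub1} and Markov's inequality, the hypotheses of Lemma \ref{stab} hold for $m(z)$ and $m(z')$ with probability at least $1/2$. Combining its conclusion with \eqref{conc} gives $|\E m(z)-\E m(z')|\le C\eta^{9\kappa}$. Now \eqref{sub2} with $\zeta=\E m(z)$ gives $\E\mathcal V\le C\Lambda^N\eta^{9\kappa}\le C\eta^{2\kappa}$, which implies \eqref{step}. Summing \eqref{step} over the heights $\eta,2\eta,4\eta,\dots$ yields $\E\Theta(u+\ii\eta)\ge4b-C\eta_0^\kappa\ge2b$. This closes the induction.

So all points of $I_0$ are extended. Summing \eqref{step} also gives
$$|\E m(u+\ii\eta)-\E m(u+\ii y)|\le Cy^\kappa\qquad(n^{-c_0}\le\eta\le y\le\eta_0).$$
Letting $n\to\infty$, we get the same bound for $m_\mu$ and all $0<\eta\le y\le\eta_0$. Hence $m_\mu$ extends continuously to $I_0$, with $\Im m_\mu\ge2b$ there. The two bounds and (A3) show that $\E m-m_\mu\to0$ uniformly for $u\in I_0$ and $n^{-c_0}\le\eta\le10$. With \eqref{conc}, this proves the proposition for these heights.

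\emph{Step 2: smaller heights.} We may assume $\delta<c_0$. Take $r=n^{-\delta/10}$ and $z'=u+\ii n^{-c_0}$. Enlarge $\Omega$ so that it contains a disc of fixed radius around $\E m(z')$. Fix $\eps>0$ so small that $2\eps<c_0$ and $2N\eps<\kappa\delta$, where $N$ is the exponent in Proposition \ref{sub}.

Suppose that $\|\Gamma_{ij}(u+\ii y)\|_q\le C_q$ for all $q$ and all $y\ge\eta_1$. This is true for $\eta_1=n^{-c_0}$. Let $\eta=\max(n^{-\eps}\eta_1,n^{-1+\delta})$. Then \eqref{range} holds. By \eqref{mono}, so does \eqref{apriori} with $\Lambda_0=n^\eps$, and $\Lambda^N\le n^{\kappa\delta}$.

Take a grid of spacing $n^{-3}$ on the segment from $z'$ to $u+\ii\eta$, and let $e=n^{2\kappa\delta}r^2$. By \eqref{sub1} and Markov's inequality, w.o.p. every grid point $z$ with $m(z)\in\Omega$ satisfies $|m(z)-m_A(z+tm(z))|\le e$. For these points Lemma \ref{stab} gives
\begin{equation}\label{fine}
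|m(z)-m(z')|\le Cn^{-8\kappa\delta}.
\end{equation}
Between neighbouring grid points $m$ changes by at most $1/n$. So \eqref{fine} at one point puts $m$ in $\Omega$ at the next. Starting from $z'$, we obtain \eqref{fine} w.o.p. on the whole segment.

Now \eqref{sub2} with $\zeta=\E m(z')$ gives $\|\mathcal V\|_p\le Cn^{-7\kappa\delta}$ for every $p$. Hence w.o.p. $\Theta(z)\ge\Theta(z')-o(1)\ge b$ on the segment. By \eqref{apriori} we also have $\max_\ell|G_{\ell\ell}(z)|\le n^{2\eps}\le n^{c_0}$ w.o.p. Lemma \ref{bound} therefore restores the bound $\|\Gamma_{ij}(u+\ii y)\|_q\le C_q$ for all $y\ge\eta$. After at most $1+1/\eps$ repetitions we reach the height $n^{-1+\delta}$. The assertion about $m$ follows from \eqref{fine}, Step 1 and the continuity of $m_\mu$.
\end{proof}

This completes the proof of Theorem \ref{main3}(a). Let $J$ be a compact interval of extended energies containing $I$ in its interior. Cover $J$ by finitely many intervals $I_0$. Since $m$ and $\Gamma_{ij}$ are $\eta^{-2}$-Lipschitz, a union bound over a grid gives the local law in (b), with $J$ in place of $I$. As $\delta$ is arbitrary, \eqref{mono} also shows that for each fixed $\eps>0$, w.o.p.
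\begin{equation}\label{Gamma}
\Gamma_{ij}(u+\ii\eta)\le n^\eps\Big(1+\frac1{n\eta}\Big)\qquad\text{for all }i\ne j,\ u\in J,\ \eta>0 .
\end{equation}
A unit eigenvector $v$ with eigenvalue $\lambda$ satisfies $|v_\ell|^2\le n^{-1}\Im G_{\ell\ell}(\lambda+\ii/n)$. This proves the rest of (b).

\subsection{Local statistics}

We now prove Theorem \ref{main3}(c). Apply Lemma \ref{split} with $r=n^{-c_0}$. Let $V$ be an independent copy of the Gaussian ensemble, and put
$$\tau=n^{-1+c_0/4},\qquad H_s=A+(1-s/t)^{1/2}W+s^{1/2}V\quad(0\le s\le\tau).$$
Then $H_0=H$ and $H_\tau=\tilde H+\tau^{1/2}V$, where $\tilde H=A+(1-\tau/t)^{1/2}W$.

Let $H'$ be $\tilde H$, or $H_s$ for any sequence $s=s_n\in[0,\tau]$. Its coordinates are independent, and w.o.p. they differ from those of $H$ by at most $n^{-3/4}$. For a coordinate $x_a$ and an independent copy $x_a'$, put
$$v(\varrho)=\tfrac12\E\big[(x_a-x_a')^2;\ |x_a|,|x_a'|\le\varrho\big]=\P(|x_a|\le\varrho)^2\Var\big(x_a\,\big|\,|x_a|\le\varrho\big).$$
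For $n^{-c_0/100}\le\varrho\le1$, the corresponding quantity for $H'$ is at least $\frac12v(\varrho/2)-O(n^{-3/2})$. So $H'$ satisfies (A1) and (A2) with $c_0/100$ in place of $c_0$. Also $\E\av{(H'-H)^2}\to0$. By the resolvent identity, $H'$ has the same limit $\mu$ and the same extended energies as $H$. Consequently the local law and \eqref{Gamma} hold on $J$ for $\tilde H$, and for $H_s$ uniformly in $s$.

The first step is to treat $H_\tau$. We use the following special case of \cite[Theorem 2.2]{LSY} and \cite[Theorem 2.5]{LY}. Both papers are written for $\beta=1$ and state that their results hold for $\beta=2$ with notational changes.

\begin{theorem}[Landon--Sosoe--Yau, Landon--Yau]\label{dbm}
Let $\eta_*=n^{-1+c_0/8}$. Let $D$ be a deterministic real diagonal matrix with $\|D\|\le n^C$, such that $c\le\Im m_D(u'+\ii\eta)\le C$ for $|u'-u|\le n^{-1/4}$ and $\eta_*\le\eta\le10$. Let $\rho_\tau$ be the probability density whose Stieltjes transform solves $m_\tau(z)=m_D(z+\tau m_\tau(z))$. Then, for smooth test functions and uniformly in $D$, the matrix $D+\tau^{1/2}V$ satisfies \eqref{corr} with $\rho=\rho_\tau$. If $u$ is the $j/n$-quantile of $\rho_\tau$ and $cn\le j\le(1-c)n$, then its gaps at the index $j$ are universal, with $\rho=\rho_\tau$.
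\end{theorem}

Condition on a value of $\tilde H$ for which the local law holds on $J$ down to the height $\eta_*$. The complementary event is negligible, since the sum in \eqref{corr} is $O(n^k)$. By the invariance of $V$ we may take $\tilde H$ to be a diagonal matrix $D$.

To meet the bound on $\|D\|$, we move each entry $d$ of $D$ outside $[-n^{k+2},n^{k+2}]$ to the nearer endpoint. We do so in unit time, with $1/d$ moving linearly. W.o.p. $\|\tau^{1/2}V\|\le1$, and then a unit eigenvector $v$ of $D+\tau^{1/2}V$ with bounded eigenvalue has $\|Dv\|=O(1)$. That eigenvalue moves with speed at most $\sum_\ell|\dot d_\ell||v_\ell|^2\le n^{-k-2}\|Dv\|^2$. So for smooth $f$ the statistics \eqref{corr} and \eqref{gap} change by $o(1)$. On bounded sets $m_D$ also changes by $o(1)$. Thus Theorem \ref{dbm} applies.

It remains to identify $\rho_\tau$. Put $w=z+\tau m_\tau(z)$. Then $\tau\av{|D-w|^{-2}}=\tau\Im m_\tau/\Im w\le1$. Hence $|m_\tau|\le\tau^{-1/2}$ and $|w-z|\le\tau^{1/2}$. Let $z$ be close to $I$. If $\Im w<\eta_*$, then
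$$\av{|D-w|^{-2}}\ge\Im m_D(\Re w+\ii\eta_*)/\eta_*\ge c/\eta_*>1/\tau,$$
which is impossible. So the local law applies at $w$, and $m_\tau(z)=m_D(w)=m_\mu(z)+o(1)$. It follows that $\rho_\tau=\rho+o(1)$ uniformly near $I$. By analyticity $m_\tau\to m_\mu$ on the whole upper half plane, so $\rho_\tau$ converges weakly to $\mu$. Its $j/n$-quantile is therefore $u_j+o(1)$ when $u_j\in I$.

Rescaling a smooth test function by a factor $1+o(1)$ changes it by at most $o(1)$ times a fixed bump function. We conclude that (c) holds for $H_\tau$ and smooth $f$. The second step is to return to $H$.

\begin{lemma}\label{compare}
Let $\Phi$ be a smooth function on Hermitian matrices whose derivatives of order at most three are bounded by $n^C$. Suppose that w.o.p., uniformly in $s$, its second and third derivatives in each coordinate (diagonal or not) are $O(n^{c_0/2})$ at $H_s+R$, for all block perturbations $R$ in a block containing that coordinate. Then $\E\Phi(H_\tau)-\E\Phi(H)=O(n^{-c_0/4})$.
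\end{lemma}

\begin{proof}
Gaussian integration by parts gives
$$\frac d{ds}\E\Phi(H_s)=\sum_a\E\Big(\frac{\partial_a^2\Phi}{2\beta n}-\frac{w_a\,\partial_a\Phi}{2t(1-s/t)^{1/2}}\Big)+O(n^{c_0/2}),$$
where the error comes from the diagonal of $V$. By \eqref{zero}, the summand equals
$$\frac1{2\beta n}\E\,\chi_a\partial_a^2\Phi+O(rn^{-1+c_0/2})=O(n^{-1-c_0/2}).$$
Now sum over $a$ and integrate over $[0,\tau]$.
\end{proof}

\emph{Correlations.} Any $f\in C_c(\R^k)$ is a uniform limit of linear combinations of products of smooth functions of one variable, supported in a fixed box. The approximation error is dominated by a small multiple of one such product. So it suffices to treat products. The sum in \eqref{corr} is then a polynomial $\Phi$ in statistics $\tr\phi(n(H-u))$ with $\phi\in C_c^\infty(\R)$.

By the Helffer--Sj\"ostrand formula, such a statistic equals $\int h(z)\tr G(z)\,d^2z$, where $h$ is supported in $|z-u|\le C/n$ and $|h(z)|\le Cn(n|\Im z|)^4$. For $1\le l\le3$, the $l$-th derivative of $\tr G$ in a coordinate of the block $i,j$ is $O(\Gamma_{ij}^l/|\Im z|)$. By \eqref{Gamma}, the corresponding derivative of the statistic is $O(n^{3\eps})$ w.o.p. The statistic itself is $O(\Im m(u+\ii/n))=O(n^\eps)$, and by \eqref{rank} this persists under block perturbations. The trivial bound $\|G\|\le1/|\Im z|$ gives the deterministic polynomial bounds. So Lemma \ref{compare} applies when $\eps$ is small, and \eqref{corr} holds for $H$.

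\emph{Gaps.} We may take $f$ smooth. Put $\eps_1=c_0/20$, $\eta=n^{-1-\eps_1}$ and $h=n^{-1-\eps_1/2}$. Let $\psi$ be a smooth function from $\R$ to $[0,1]$ that equals $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$. Define
$$\mathcal N(u)=\sum_\ell\Big(\frac12+\frac1\pi\arctan\frac{u-\lambda_\ell}\eta\Big),\qquad\tilde\lambda_j=\min J+\int_J\psi(j-\mathcal N(u))\,du .$$
By \eqref{absG}, \eqref{rank} and \eqref{Gamma}, w.o.p. $\av{|G(u+\ii/n)|}\le n^{\eps_1/4}$ for all $u\in J$, for $H_s$ and all its block perturbations. Hence
$$\sum_{\ell:\,|\lambda_\ell-u|\ge h}\frac\eta{|\lambda_\ell-u|}\le\frac{2\eta}h\av{|G(u+\ii/n)|}=o(1).$$
It follows that $\mathcal N(u)\ge j-o(1)$ when $u\ge\lambda_j+h$, and $\mathcal N(u)\le j-1+o(1)$ when $u\le\lambda_j-h$. So $|\tilde\lambda_j-\lambda_j|\le h$ whenever $\lambda_j\in J$. Moreover, only the range $|u-\lambda_j|\le h$ contributes to the derivatives of $\tilde\lambda_j$.

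We have $\partial_a\mathcal N(u)=-\frac1\pi\Im\tr(\Delta_aG(u+\ii\eta))$, and similarly for diagonal coordinates. By \eqref{Gamma}, the $l$-th derivative of $n\tilde\lambda_j$ is therefore $O(n^{2l\eps_1})$ w.o.p., for $1\le l\le3$. So Lemma \ref{compare} applies to \eqref{gap} with $\tilde\lambda$ in place of $\lambda$. If $u_j\in I$, then $\lambda_j,\dots,\lambda_{j+k}$ lie in $J$ with probability $1-o(1)$, by (A3) and \eqref{conc}. This holds for both $H$ and $H_\tau$. Replacing $\tilde\lambda$ by $\lambda$ thus costs $o(1)$, and Theorem \ref{main3} is proved.

\subsection{Wigner and L\'evy matrices}\label{sec:wigner}

Let $H$ be as in Definition \ref{def:wigner}. By the classical criterion for normal convergence \cite{GK}, condition (i) is equivalent to
\begin{equation}\label{clt}
n\P(|x|>\delta b_n)\to0\ \text{ for all }\delta>0,\qquad\sigma_n^2:=nb_n^{-2}\Var(x1_{|x|\le b_n})\to\sigma^2,
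\end{equation}
with $\sigma=1$.

Suppose that \eqref{clt} holds along a subsequence, with any $\sigma\in[0,\infty)$. We claim that the spectral distribution converges along it to the semicircle law dilated by $\sigma$. The limit is not affected by perturbations of rank $o(n)$, or by perturbations $B$ with $\av{B^2}=o(1)$. So we may discard the diagonal, and truncate $x$ at $\delta_nb_n$, where $\delta_n\to0$ slowly. The mean of the resulting matrix has a constant value $o(1)$ above the diagonal. Split the indices into about $\eps n$ consecutive blocks. This writes the mean as a matrix of rank $O(\eps n)$ plus a block diagonal $B$ with $\av{B^2}=o(1)$, so the mean may be discarded too. What remains satisfies the Lindeberg condition, and \cite[Theorem 2.9]{BS} gives the claim. (The case $\sigma=0$ is immediate.) In particular, (i) implies (ii).

Next we check admissibility. Assume either (i), in which case we put $\alpha=2$, or that $H$ is a L\'evy matrix. We use standard facts about domains of attraction \cite[Chapter XVII]{Fel}. The function $U(s)=\E x^21_{|x|\le s}$ is regularly varying with index $2-\alpha$. Moreover $nU(b_n)\ge cb_n^2$, $b_n\ge c\sqrt n$, and $\E|x|^{\alpha/2}<\infty$. The last two facts give (A1) for small $c_0$.

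For large $s$ we have $\Var(x\mid|x|\le s)\ge cU(s)$. This is clear if the variance is finite, and otherwise the square of the truncated mean is $o(U(s))$. For any $\gamma\in(2-\alpha,2)$, Potter's bounds give $U(rb_n)\ge cr^\gamma U(b_n)$ when $n^{-1/10}\le r\le1$. This is (A2). So $H$ is admissible, and we can take $\gamma<1$ when $\alpha>1$. Theorem \ref{main3} now yields Corollary \ref{levy}. When $\alpha=2$ it shows that all of $(-2,2)$ is extended. This proves Theorem \ref{main2} and the implication from (i) to (iii).

Assume (iii), and take $f\ge0$ in $C_c(\R)$ with integral one. The probability densities $u\mapsto\E\sum_jf(n(\lambda_j-u))$ converge to $\rho_{sc}$ at every point of $(-2,2)$. By Scheff\'e's lemma they converge in $L^1(\R)$. They are convolutions of the expected spectral distribution with an approximate identity, so (ii) follows.

Finally, assume (ii). The expected spectral mass outside $[-3,3]$ is $o(1)$. So the expected number of indices with $\Im G_{\ell\ell}(\ii)<1/20$ is $o(n)$. Choose an index $j$ for which $\Im G_{jj}(\ii)\ge1/20$ with probability $1-o(1)$. Let $y$ be column $j$ without its diagonal entry, and let $B$ be the imaginary part of the resolvent at $\ii$ of the corresponding minor. With probability $1-o(1)$, we have $y^*By\le|G_{jj}(\ii)|^{-1}\le20$ and, by \eqref{rank}, at least $n/2$ of the $B_{\ell\ell}$ exceed $1/30$.

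Let $\hat y$ be $y$ minus an independent copy of $y$. Then $\hat y^*B\hat y\le80$ with probability $1-o(1)$. The coordinates of $\hat y$ are independent and symmetric, so we may multiply them by independent random signs. By the Paley--Zygmund inequality for these signs, $\hat y^*B\hat y\ge\frac12\sum_\ell B_{\ell\ell}|\hat y_\ell|^2$ with conditional probability at least $1/12$. Hence $\sum_\ell B_{\ell\ell}|\hat y_\ell|^2\le160$ with probability $1-o(1)$.

Let $x'$ be an independent copy of $x$. We have shown that a sum of $\lfloor n/2\rfloor$ independent copies of $(x-x')^2/b_n^2$ is at most an absolute constant with probability $1-o(1)$. This forces $n\P(|x-x'|>\delta b_n)\to0$ for every $\delta>0$. Otherwise, along a subsequence, any fixed number of the terms would exceed $\delta^2$ with probability bounded below. By Chebyshev's inequality it also forces $n\E\min((x-x')^2/b_n^2,4)=O(1)$. Since $b_n\to\infty$, these two facts give the first condition in \eqref{clt} and the boundedness of $\sigma_n$. By (ii) and the claim above, every limit point of $\sigma_n$ equals $1$. This is (i), and the proof of Theorem \ref{main1} is complete.

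\section{Concluding remarks}\label{remarks}

Theorem \ref{main3} does not require identical distributions. Consider a real symmetric matrix with independent centered entries $n^{-1/2}x_{\ell k}$. Suppose that the $x_{\ell k}^2$ are uniformly integrable, that their expectations are bounded below, and that the variances in each row sum to $1+o(1)$. The semicircle law holds by \cite{GNT}, and the matrix is admissible with every exponent. So all conclusions of Theorem \ref{main3} hold on $(-2,2)$. This extends the universality theorems of \cite{Agg} for generalized Wigner matrices, by replacing the bound on moments of order $2+\eps$ with uniform integrability.

If the law of the entries may depend on $n$, then the semicircle law alone no longer implies universality, and some hypothesis such as (A2) is needed. For example, let the entries equal $\pm d^{-1/2}$ with probability $d/(2n)$ each, and zero otherwise, where $d=\frac12\log n$. The semicircle law holds, but the expected number of zero rows is about $\sqrt n$, so \eqref{corr} fails at $u=0$. Our hypotheses cover such sparse matrices only when $d$ is at least a power of $n$. For Erd\H os--R\'enyi graphs, Henheik and Knowles \cite{HK} reach $d\ge(\log n)^{2+\eps}$ by a different method, based on \cite{BH}.

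Three questions about L\'evy matrices are left open. For $\alpha=1$, every energy is predicted to be extended \cite{TBT}, but our criterion in Theorem \ref{main3}(a) needs $\gamma<1$. For $\alpha<1$, the Poisson statistics predicted beyond the mobility edge are not addressed here. Finally, the extended set is open, so our results say nothing about the statistics at the mobility edge itself.

\end{document}
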